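\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Limiting shapes for the centrally seeded sandpile:\\ existence, convexity and sharp asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the abelian sandpile in $\Z^d$, with $n$ particles added at the origin to a constant background $h\le 2d-2$. We prove that the cluster has a limiting shape for every $d\ge2$ and every such $h$.

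In the plane this shape is always convex, and for $h\le1$ it is not a polygon. For $h=2$ we construct the scaling limit explicitly. The side of the square cluster is asymptotic to $\sqrt{(3-2a)n}$, where $a=0.36835\ldots$ is the real root of $2a^3-5a^2+7a-2$. As $h\to-\infty$, the shape is a disc of area $1/(2+a-h)$, up to a relative error of exact order $h^{-2}$.
\end{abstract}

\section{Introduction}

The abelian sandpile becomes a growth model when $n$ particles are placed at the origin of $\Z^d$, on top of $h$ particles at every site, and spread by topplings. The basic question is what the region they cover looks like for large $n$.

Fey-den Boer and Redig \cite{FR} treated the two ends of the range of $h$. For $h=2d-2$ they proved that the toppled sites form a cube, and left its size open. For $h\to-\infty$ they proved that the cluster approaches a ball in measure. Levine and Peres \cite{LP} improved the second result, by enclosing the boundary between two spheres whose radii have ratio $1+O(1/|h|)$. Fey, Levine and Peres \cite{FLP} showed that the diameter has order $n^{1/d}$ for every $h\le2d-2$. For $d=h=2$ they bound the half-side of the square by about $1.13\sqrt n$, and report that simulations by Wilson give about $0.75\sqrt n$.

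Pegden and Smart \cite{PS} proved that the rescaled number of topplings converges, and Bou-Rabee \cite{BR} extended this to general backgrounds. The limit solves a degenerate elliptic equation. In the plane, Levine, Pegden and Smart \cite{LPS1,LPS2} described this equation by an Apollonian packing and constructed local piecewise quadratic solutions. These theorems do not give convergence of the cluster, since sites may topple where the limit vanishes.

Holroyd et al.\ \cite{HL} asked whether the planar shape is a regular $(12-4h)$-gon. Shmalo \cite{Sh} excluded this for $h\le1$ by bounding the angles of corners (see the account in \cite{Ka}). Polygons with more sides remained possible. Kalinin \cite{Ka} proved that every subsequential limit of the planar clusters has straight boundary segments facing the four axes, and hence is not a disc.

In this paper we first show that the limiting shape exists in every dimension (Theorem \ref{exist}). In the plane we show that it is convex (Theorem \ref{convex}) and, for $h\le1$, not a polygon (Theorem \ref{nopoly}). We then give sharp planar forms of both sandpile theorems of \cite{FR}: the exact size of the square (Theorem \ref{square}), and the exact order of convergence to the disc (Theorem \ref{rate}).

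Section \ref{defs} contains the definitions and a summary of the results. Section \ref{compare} collects the comparison principles, and the theorems are proved in Section \ref{results}.

\section{Model definitions and results}
\label{defs}

Fix $d\ge2$ and an integer $h\le2d-2$, and put $K=2d-1-h$. Initially the origin has height $n+h$ and all other sites have height $h$. A site of height at least $2d$ topples, giving one particle to each neighbor. Let $T_n(x)$ be the total number of topplings at $x$.

On lattice functions we write $\Delta q(x)=\sum_{y\sim x}(q(y)-q(x))$. The least action principle \cite{FLP} says that $T_n$ is the smallest function $q:\Z^d\to\{0,1,\ldots\}$ with $\Delta q+n\delta_0\le K$. The toppling cluster is $\T_n=\{T_n>0\}$. The particle cluster is $\V_n=\T_n\cup\partial\T_n$, where $\partial$ of a lattice set is its exterior boundary.

\begin{definition}
A compact set $S\subset\R^d$ is the \emph{limiting shape} if, for every $\epsilon\in(0,1)$ and all large $n$,
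$$(1-\epsilon)n^{1/d}S\cap\Z^d\subseteq\T_n\subseteq\V_n\subseteq(1+\epsilon)n^{1/d}S.$$
\end{definition}

Throughout, $a=0.36835\ldots$ and $b$ are the real numbers given by
\begin{equation}\label{cubic}
2a^3-5a^2+7a-2=0,\qquad b=1-a.
\end{equation}
We prove that $S$ always exists. For $d=2$ we obtain the following.
\begin{itemize}
\item $S$ is convex. It is a polygon only for $h=2$.
\item For $h=2$, its half-side is $\frac12\sqrt{3-2a}=0.7522\ldots$, in agreement with Wilson's simulations.
\item As $h\to-\infty$, its inner and outer radii are both $(\pi(2+a-h))^{-1/2}(1+O(h^{-2}))$, and their ratio is at least $1+ch^{-2}$ with $c>0$.
\end{itemize}
We do not obtain a formula for the planar shape when $h\le1$. For $d\ge3$ we leave open whether $S$ is convex, and whether it can be a ball when $h<d$.

\section{Comparing toppling functions}
\label{compare}

\begin{lemma}\label{local}
Let $Z\subseteq\Z^d\setminus\{0\}$. If $q\ge0$ is integer valued, $\Delta q\le K$ on $Z$, and $q\ge T_n$ on $\partial Z$, then $q\ge T_n$ on $Z$.
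\end{lemma}

\pf Replace $T_n$ by $\min(T_n,q)$ on $Z$. The new Laplacian is at most $\Delta q$ at changed sites, and at most $\Delta T_n$ elsewhere. By least action, no site has changed. \qed

The following monotonicity is known; see \cite{AS,Ka}.

\begin{lemma}\label{mono}
$T_n(x)$ is nonincreasing in each $|x_i|$.
\end{lemma}

\pf Let $q$ be the reflection of $T_n$ in the hyperplane $x_i=j+\frac12$, with $j\ge0$. Let $Z=\{x:x_i>j,\ T_n(x)>q(x)\}$. Since $T_n-q$ is odd under the reflection, $q\ge T_n$ on $\partial Z$. So $Z$ is empty, by Lemma \ref{local}. \qed

We now pass to the continuum. Write $q_A(x)=\frac12x^tAx$. Let $\Gamma$ be the closure of the set of symmetric matrices $A$ for which some $q:\Z^d\to\Z$ satisfies $q\ge q_A$ and $\Delta q\le K$. Put
$$F(A)=\inf\{s:A-\tfrac sdI\in\Gamma\}.$$
Then $F$ is monotone and Lipschitz, and $F(A+sI)=F(A)+ds$.

Consider functions $v$ that lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$. They are twice differentiable almost everywhere. We call $v$ a \emph{subsolution}, \emph{supersolution} or \emph{solution} if $F(\nabla^2v)$ is almost everywhere $\ge0$, $\le0$ or $=0$, respectively. For a subsolution $v$ and a supersolution $w$ on a bounded open set $O$, both continuous on $\bar O$, we have
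\begin{equation}\label{max}
\max_{\bar O}(v-w)=\max_{\partial O}(v-w).
\end{equation}
Otherwise, for small $\epsilon>0$, the maximum of $v-w+\epsilon|x|^2$ exceeds its boundary values. By the Alexandrov maximum principle \cite[Section 9.1]{GT}, we then have $\nabla^2v\le\nabla^2w-2\epsilon I$ on a set of positive measure, which is impossible.

Let $\Phi$ be the fundamental solution, $-\Delta\Phi=\delta_0$. The next proposition is essentially that of \cite{PS,BR}. We recall the argument in the form we need.

\begin{proposition}\label{limit}
The functions $n^{-2/d}T_n(\lfloor n^{1/d}x\rfloor)$ converge, locally uniformly off the origin, to a compactly supported $u\ge0$ with $\Delta(u-\Phi)$ bounded.
\begin{enumerate}
\item If a smooth $\varphi$ touches $u$ from below at $x\ne0$, then $F(\nabla^2\varphi(x))\le0$. Off the origin $u$ is a supersolution, and it is a solution where it is positive.
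\item Let $O$ be bounded and open, $0\notin\partial O$, and let $\psi$ be continuous on $\bar O\setminus\{0\}$. If $0\in O$, assume that $\psi-\Phi$ is bounded near $0$. If $\psi$ is a subsolution and $\psi\le u$ on $\partial O$, then $\psi\le u$ in $O$. If $\psi$ is a nonnegative supersolution and $\psi\ge u$ on $\partial O$, then $\psi\ge u$ in $O$.
\end{enumerate}
\end{proposition}

\pf The function $\Delta T_n+n\delta_0$ lies between $\min(0,-h)$ and $K$, and its support has diameter $O(n^{1/d})$ \cite{FLP}. Convolution with the lattice Green function therefore gives convergence along subsequences. Let $u$ be a subsequential limit.

{\it Part 1.} Let $\varphi$ touch $u$ from below at $x$, and let $A<\nabla^2\varphi(x)$. For a suitable quadratic $Q$ with Hessian $A$, the function $u-Q$ has a strict local minimum at $x$. Move a corresponding lattice minimum to the origin and subtract an integer affine function from $T_n$. On balls of growing radius this gives integer functions $q_n$ with
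$$q_n(0)=0,\qquad q_n(y)\ge q_A(y)-d|y|,\qquad \Delta q_n\le K.$$
These inequalities bound $q_n$ at each site, by induction on the distance to $0$. A pointwise subsequential limit shows that $A-\epsilon I\in\Gamma$ for all $\epsilon>0$.

Suppose next that $\varphi$ touches $u$ from above at $x$, that $u(x)>0$, and that $F(\nabla^2\varphi(x))<0$. Choose a rational $A>\nabla^2\varphi(x)$ with $F(A)<0$, and an integer function $q\ge q_A$ with $\Delta q\le K$. Let $NA$ have even entries. Replacing $q(y)$ by
$$q_A(y)+\min_{y'\in N\Z^d}(q-q_A)(y+y')$$
preserves these properties and makes $q-q_A$ bounded. There are a small ball about $x$ and a quadratic $Q$ with Hessian $A$, positive on the ball, with $Q>u$ on its boundary and $Q(x)<u(x)$. After adding integer affine functions, the rescalings of $q$ converge to $Q$. This contradicts Lemma \ref{local}. Part 1 follows by testing at points of twice differentiability.

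{\it Part 2.} Let $u_\lambda=\lambda^2u(\cdot/\lambda)$, which has singularity $\lambda^d\Phi$. Apply (\ref{max}) on $\{\psi>u_\lambda+\epsilon\}$ with $\lambda>1$, or on $\{u_\lambda>\psi+\epsilon\}$ with $\lambda<1$. For $\lambda$ near $1$ these sets stay away from $0$ and $\partial O$, so they are empty. Let $\lambda\to1$ and then $\epsilon\to0$.

Finally, part 2 shows that any two subsequential limits agree. \qed

For $d=2$ the function $F$ is known. Start with the unit discs centered at $1+2\Z[i]$. The four-sided \emph{gaps} between them are translates of the one centered at $i$, which is filled as follows. To a reduced fraction $p/q\in[0,1]$ associate the vector $v=(q,2ip)\in\C^2$ and the two discs $D_v^\pm$ with centers $\pm q^{-2}+2ip/q$ and radius $q^{-2}$. If $v,w$ belong to Farey neighbors $p/q<p'/q'$, their four discs bound a gap $G(v,w)$. Inserting $D^\pm_{v+w}$ splits it into $G(v,v+w)$, $G(v+w,w)$ and two three-sided gaps. A three-sided gap is split into three by its inscribed disc.

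Splitting all gaps $j$ times gives \emph{stage} $j$. All stages together give the Apollonian band packing. On a disc $D$ of the packing, with center $z_D$ and radius $r_D$, put $g(z)=r_D-|z-z_D|$. Put $g=0$ elsewhere. The theorem of Levine, Pegden and Smart (\cite{LPS2}, \cite[Theorem 1.2]{LPS1}) states that
\begin{equation}\label{pde}
F(A)=\operatorname{tr}A-k-g(z(A)-k),\qquad z(A)=A_{11}-A_{22}-2iA_{12},\quad k=2-h.
\end{equation}
It is formulated in \cite{LPS1} for $h=0$; adding multiples of $x_1(x_1-1)/2$ gives the other values. The function $g$ is $1$-Lipschitz and $2\Z[i]$-periodic, takes values in $[0,1]$, and vanishes on the imaginary axis. In particular, $v$ is a supersolution if $\Delta v\le k$, and a subsolution if $\Delta v\ge k+1$.

\section{Limiting shape results}
\label{results}

\subsection{The sandpile model in $\Z^d$, for every $h$}

Let $\Omega=\{u>0\}\cup\{0\}$. For $I\subseteq\{1,\ldots,d\}$, let $x_I$ be obtained from $x$ by setting the coordinates outside $I$ to zero.

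\begin{theorem}\label{exist}
For all $d\ge2$ and $h\le2d-2$, the limiting shape exists. With $m=\min(d,K)$, it is
$$S=\{x:\ x_I\in\bar\Omega\text{ whenever }|I|=m\}.$$
\end{theorem}

For $h<d$ this says that $S=\bar\Omega$. For $h\ge d$ the shape is a finite intersection of cylinders, and so is not a ball. For $h=2d-2$ it is the cube of \cite{FR}.

\medskip\pf We first show that $x\in\T_n$ if and only if $x_I\in\T_n$ whenever $|I|=m$. One direction is Lemma \ref{mono}. For the other, let $x\notin\T_n$ have nonnegative coordinates, and choose a minimal $y\notin\T_n$ with $0\le y\le x$. Each nonzero coordinate gives $y$ a neighbor that toppled. Since $y$ did not topple, it has at most $K$ nonzero coordinates. Hence $y\le x_I$ for some $I$ of size $m$, and $x_I\notin\T_n$.

The set $\Omega$ is open, and by Lemma \ref{mono} it is closed under decreasing any $|x_i|$. Therefore
\begin{equation}\label{star}
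(1-\epsilon)\bar\Omega\subset\Omega.
\end{equation}
For large $n$, Proposition \ref{limit} and Lemma \ref{mono} show that all sites of $(1-\epsilon)n^{1/d}\bar\Omega$ topple. This gives the inner bound.

For the outer bound, let $x\in\T_n$, $y=x_I$ and $r=\lfloor\delta n^{1/d}\rfloor$. Consider
$$Z=\{z:|z_i-y_i|<r\text{ for }i\in I\},\qquad q(z)=\tfrac12\sum_{i\in I}(z_i-y_i)(z_i-y_i-1).$$
We have $q\ge0$, $\Delta q=m\le K$ and $q(y)=0<T_n(y)$. By Lemma \ref{local}, either $0\in Z$ or some $z\in\partial Z$ has $T_n(z)>r(r-1)/2$. In the second case the same holds at $z_I$, so $n^{-1/d}z_I\in\Omega$ for large $n$. In both cases $n^{-1/d}y$ is within $d\delta$ of $\Omega$. By (\ref{star}), $(1+\epsilon)\Omega$ is a neighborhood of $\bar\Omega$. Taking $\delta$ small gives the outer bound for $\T_n$ and $\V_n$. \qed

From now on $d=2$ and $k=2-h=K-1$.

\subsection{Convexity in $\Z^2$}

\begin{theorem}\label{convex}
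For every $h\le2$, the limiting shape is convex.
\end{theorem}

We compare $T_n$ with its own translates. This is a lattice counterpart of the nodal line arguments used for planar free boundaries, as in \cite{CS}.

\medskip\pf For $v\in\Z^2$, put $P(v)=\{T_n>T_n(\cdot-v)\}$ and $N(v)=\{T_n<T_n(\cdot-v)\}$. By Lemma \ref{local}, every component of $P(v)$ contains the origin. So $P(v)$ is connected, and so is $N(v)=P(-v)+v$. The two sets are disjoint, and lie in $\T_n$ and $\T_n+v$ respectively.

Suppose that $S$ is not convex. Since it is star-shaped, some boundary point of its convex hull is not in $S$. So there are a supporting line $\ell$ and distinct points $p,q\in\ell\cap S$ with no point of $S$ between them. Put $v=(q-p)/2$, and let $p',q'$ be the first and last points of $\ell\cap S$ in the direction $v$. The points
$$p_1=p',\qquad p_2=p+v,\qquad p_3=q,\qquad p_4=q'+v$$
lie on $\ell$ in this order. Moreover $p_1,p_3\in S\setminus(S+v)$ and $p_2,p_4\in(S+v)\setminus S$. Choose $\delta$ so that the discs $B(p_j,4\delta)$ are disjoint and each meets only one of $S$ and $S+v$.

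Take $v_n\in\Z^2$ with $v_n/\sqrt n\to v$, and rescale the lattice by $n^{-1/2}$. By Theorem \ref{exist}, for large $n$ there is a path in $P(v_n)$ from $B(p_1,\delta)$ to $B(p_3,\delta)$, staying within $\delta$ of $S$. Likewise there is a path in $N(v_n)$ from $B(p_2,\delta)$ to $B(p_4,\delta)$, within $\delta$ of $S+v$. Join each endpoint by a segment to the corresponding point $p_j+2\delta\nu$, where $\nu$ is the outer unit normal of $\ell$. We obtain two disjoint curves in a half-plane, with endpoints alternating along its boundary. This is impossible. \qed

\subsection{The sandpile model in $\Z^2$, with $h\le1$}

\begin{theorem}\label{nopoly}
For $h\le1$, the limiting shape has no corner on a horizontal or vertical supporting line. In particular, it is not a polygon.
\end{theorem}

We magnify $u$ at a supposed corner. Some limit of the magnifications turns out to be homogeneous, and it satisfies two incompatible ordinary differential inequalities.

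\medskip\pf Here $\Omega$ is the interior of $S$. Suppose that there is a corner on the right supporting line. Center coordinates at it, with $t$ pointing left and $y$ vertical. After a reflection, the open tangent cone is
$$\Sigma=\{t>0,\ s_0<y/t<s_1\},\qquad -\infty<s_0<s_1\le\infty.$$
If $s_1<\infty$, the corner is the only point of $S$ on the line. It then lies on the axis, and $s_1=-s_0$.

{\it Step 1.} Since $u\ge0$ and $\Delta u$ is bounded, Harnack's inequality gives $u\le Ct^2$ near the corner. The functions $r^{-2}u(r\,\cdot)$ are therefore precompact in $C^1_{\rm loc}$ as $r\to0$. Their limit points form a compact set invariant under scaling. By Birkhoff's recurrence theorem, one of them satisfies $U=\lim r_j^{-2}U(r_j\,\cdot)$ for some $r_j\to0$.

This $U$ has bounded Laplacian, vanishes off $\Sigma$, and satisfies $0\le U\le Ct^2$. It has $\Delta U\ge k$ in $\Sigma$. It is also a supersolution, because the touching property in Proposition \ref{limit} passes to uniform limits.

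{\it Step 2.} We show that $U$ is homogeneous. Fix a vector $e$ and put $\phi=\partial_eU$. For linear $\ell$, both $u(\cdot+\epsilon e)$ and $u+\epsilon\ell$ are solutions on compact parts of $\Omega$ away from the source, when $\epsilon$ is small. Apply (\ref{max}) and pass to the limit. We find that $\phi-\ell$ obeys the maximum and minimum principles on bounded open subsets of $\Sigma$.

Call a ray from $0$ \emph{straight} if $\phi$ is linear on it. The straight rays form a closed set containing the sides of $\Sigma$. Suppose that two of them bound a sector containing no other. In suitable linear coordinates this sector is $0<\eta<\xi$. Put
$$\phi_\xi(s)=\phi(\xi,\xi s)/\xi,\qquad M_c(\xi)=\max_{0\le s\le1}(\phi_\xi(s)-cs).$$
The function $\phi-c\eta-M_c(\xi_0)\xi$ is nonpositive on the boundary of the triangle $0<\eta<\xi<\xi_0$, hence inside it. So $M_c$ is nondecreasing. Recurrence gives $M_c(\xi)=\lim M_c(r_j\xi)$, so $M_c$ is constant.

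As this holds for all $c$, the concave envelope of $\phi_\xi$ does not depend on $\xi$. Neither does the convex envelope. At an extreme point of either envelope, every $\phi_\xi$ equals the envelope, and this gives a straight ray. So both envelopes are affine. But then all rays of the sector are straight, a contradiction.

{\it Step 3.} We can now write $v=U-\frac k2t^2=t^2P(s)$, where $s=y/t$ and $P$ is bounded. With $J=P-sP'$ we have $v_{yy}=P''$ and $v_{tt}=2J+s^2P''$. Also $P'(s_0)=0$ and $J(s_0)=-k/2<0$. Since $g(z)\le|\re z|$, Step 1 gives $0\le\Delta v\le|v_{tt}-v_{yy}|$ in $\Sigma$. Thus, almost everywhere on $(s_0,s_1)$,
\begin{equation}\label{ode}
2J+(1+s^2)P''\ge0,\qquad \min(P'',\,2J+s^2P'')\le0.
\end{equation}

Suppose that $s_0<0$. As long as $s<0$ and $J<0$, (\ref{ode}) gives $P''>0$ and
$$(J/s^2)'=-(2J+s^2P'')/s^3\le0.$$
So $J$ stays negative on $(s_0,0)$, and we get $P'(0)>0$ and $J(0)\le0$. If $s_1$ were finite, the same argument from the other side would give $P'(0)<0$. Hence $s_1=\infty$ in all cases.

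For $s>s_*=\max(s_0,0)$, the first inequality in (\ref{ode}) and $J'=-sP''$ show that $J/(1+s^2)$ is nonincreasing. Moreover $(P/s)'=-J/s^2$. If $J(s_*)<0$, then $(P/s)'$ is bounded below by a positive constant. If $J(s_*)=0$, then $s_0<0$ and $P(0)=0$, so $P/s\ge P'(0)>0$. In both cases $P$ is unbounded, a contradiction. \qed

\subsection{The sandpile model in $\Z^2$, with $h=2$}

Let $\Q$ be the centered square with sides of length $\sqrt{3-2a}$ parallel to the axes.

\begin{theorem}\label{square}
For $h=2$, the limiting shape is $\Q$. Almost every point of $\Q$ has a neighborhood on which $u$ is a quadratic polynomial, with $z(\nabla^2u)=z_D$ and $\Delta u=r_D$ for some disc $D$ of the packing.
\end{theorem}

We construct $u$ from quadratic pieces, indexed by the discs on a double cover of the plane. Ostojic \cite{Os} related the pieces to the map $\zeta\mapsto\zeta^{-2}$. For a directed lattice, Dhar, Sadhu and Chandra \cite{DSC} computed their positions from a discrete analytic function on such a cover, taking the arrangement of the pieces as observed. Our rule for three-sided gaps is a linear form of the construction in \cite{LPS1}. The number $a$ comes from the four-sided gaps.

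Write $\zeta=x_1+ix_2$ and $f=4\partial_\zeta u$. On the piece belonging to $D$, the graph of $f$ should be parallel to the real plane
$$L_D=\{(\zeta,\ z_D\zeta+r_D\bar\zeta):\zeta\in\C\}\subset\C^2.$$
Call $f/\zeta$ the \emph{slope} of a vector $(\zeta,f)$. A nonzero vector lies in $L_D$ exactly when its slope is on $\partial D$ and $\zeta^{-2}$ is an outer normal there. This description extends to half-planes $D$. It also shows that an element of $SL_2(\C)$, which acts on slopes by a M\"obius map, carries $L_D$ to the plane of the image disc.

A \emph{polygon} for a gap assigns a point of $\C^2$ to each corner, so that the side corresponding to an arc of $\partial D$ is a vector in $L_D$.

\begin{lemma}\label{refine}
Consider a gap of stage $0$ with center $z_*$. Prescribe first coordinates $\mu-\delta/2$ and $\mu+\delta/2$ at its bottom and top corners. There are polygons for this gap and all its subgaps, agreeing at common corners, and numbers $\sigma_G$, with the following properties.
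\begin{enumerate}
\item The right and left corners have first coordinates $\mu\mp\frac i2\delta-ib\bar\delta$, respectively. From bottom to top, the second coordinate increases by $z_*\delta+(a-b)\bar\delta$.
\item Each side of the polygon of $G$ is a sum of at most four vectors of its plane $L_D$. Their slopes lie on the corresponding closed arc, and their first coordinates have modulus at most $\sigma_G$.
\item The initial gap has $\sigma_G\le C|\delta|$. The gaps $G'$ obtained from any $G$ by $j$ splittings satisfy $\sum\sigma_{G'}^2\le C\vartheta^j\sigma_G^2$. Here $C$ and $\vartheta<1$ are absolute constants.
\end{enumerate}
\end{lemma}

\pf {\it Three-sided gaps.} Call a triangle \emph{fitted} if the slope of each side is the point where its arc touches the inscribed disc. Let $d_1,d_2,d_3$ be the sides of a fitted triangle, directed and ordered clockwise around the gap. To the new corner on arc $j$ assign the centroid plus $id_j/3$. The subgap between arcs $1$ and $2$ then has the sides
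\begin{equation}\label{child}
\tfrac13(d_1-d_2-id_1),\qquad\tfrac13(d_2-d_1+id_2),\qquad\tfrac i3(d_1-d_2),
\end{equation}
and the other two are obtained cyclically.

These triangles are again fitted. By M\"obius invariance, it suffices to check (\ref{child}) for the half-planes $\re z<0$ and $\re z>2$ and the unit disc about $1-2i$, with inscribed disc about $1$. Up to a real factor, the sides are then $(-1,0)$, $(i,2i)$, $(1-i,-2i)$. Formula (\ref{child}) gives one third of $(-1,-2i)$, $(i,2i-2)$, $(1-i,2)$. This is the same configuration with slopes translated by $2i$, as required.

For the first coordinates, put $E=\sum|d_j|^2$ and $H=\im(\bar d_1d_2)$. By (\ref{child}), their totals over the three new triangles are $(11E+12H)/9$ and $-(E+H)/3$. This linear map has eigenvalues $(4\pm\sqrt{13})/9$, both in $(0,1)$. So parts 2 and 3 hold inside a three-sided gap, with $\sigma_G=\sqrt E$.

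{\it Four-sided gaps.} Take $z_*=i$ and $\delta=1+i$. From the definitions,
$$L_{D_v^-}=\R v+\R(w-iv),\qquad L_{D_w^-}=\R w+\R(v+iw).$$
The slopes of these spanning vectors are corners of $G(v,w)$. Define the left sides of a polygon $\Pi(v,w)$, from bottom to top, to be
$$(a-b)v-a(w-iv),\qquad (a+b)w+b(v+iw).$$
Their sum is $(1+i)(av+bw)$. The map $(\zeta,f)\mapsto(i\bar\zeta,-i\bar f)$ fixes this sum and exchanges the planes of the left and right discs. We use it to define everything on the right.

Put $N=a^2+ab+b^2$. Give the two four-sided subgaps the polygons $\frac{a^2}N\Pi(v,v+w)$ and $\frac{b^2}N\Pi(v+w,w)$. They fit end to end, because
\begin{equation}\label{split}
\tfrac{a^2}N\big(av+b(v+w)\big)+\tfrac{b^2}N\big(a(v+w)+bw\big)=av+bw.
\end{equation}
With $s=ab/N$, the remaining triangle on the left has the two sides
$$\big(a-b+\tfrac{a^2b}N\big)v-s(w-iv),\qquad\big(a+b-\tfrac{b^2(a+2b)}N\big)w+s(v+iw).$$
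By (\ref{cubic}), the coefficients in large parentheses equal $-s/2$ and $s/2$. For $v=(1,0)$ and $w=(1,2i)$, the three sides are therefore
$$-s(\tfrac32-i,\,2i),\qquad s(\tfrac32+i,\,i-2),\qquad s(-2i,\,2+i).$$
The third lies in $L_{D^-_{v+w}}$. The slopes are $(-8+12i)/13$, $(-8+14i)/13$ and $-\frac12+i$. These are the points of contact of the inscribed disc, which has center $-\frac7{12}+i$ and radius $\frac1{12}$. So the triangle is fitted. Every other pair $v,w$ is the image of this pair under an element of $SL_2(\C)$, which carries the planes and the gaps along. We can thus continue recursively.

If $G(v,w)$ has received the polygon $\lambda\Pi(v,w)$, let $\sigma_G$ be a large fixed multiple of the first coordinate of $\lambda(av+bw)$. By (\ref{split}), the values of its two four-sided subgaps add up to $\sigma_G$, and each is at least $a^2\sigma_G/N$. So their sum of squares decays geometrically. The triangles split off have size $O(\sigma_G)$, and parts 2 and 3 follow. Part 1 is read off from $\Pi((1,0),(1,2i))$.

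The map $(\zeta,f)\mapsto(\bar\zeta,\bar f+2i\bar\zeta)$ reflects the gap in the line $\im z=1$, and gives the case $\delta=-1+i$. Real linear combinations give all $\delta$. The maps $(\zeta,f)\mapsto(\zeta,f+(z_*-i)\zeta)$ give all $z_*$. \qed

Call the top and bottom corners of the gaps of stage $0$ \emph{nodes}. They are the points $z=2(l+im)$ with $l,m\in\Z$. Given values $\zeta_{l,m}$ at the nodes, put $\mu_{l,m}=\frac12(\zeta_{l,m}+\zeta_{l,m+1})$ and $\delta_{l,m}=\zeta_{l,m+1}-\zeta_{l,m}$. Horizontally adjacent gaps give the same first coordinate to their common corner if
\begin{equation}\label{match}
\mu_{l,m}-\tfrac i2\delta_{l,m}-ib\bar\delta_{l,m}=\mu_{l+1,m}+\tfrac i2\delta_{l+1,m}-ib\bar\delta_{l+1,m}.
\end{equation}

We solve this on the double cover of the plane, branched at $0$. Four gaps and four discs meet at the branch point. Give each of these gaps its own copy of the node $0$. Give each of these discs an extra side, joining two copies, whose arc is the single point $0$. The resulting surface $\M$ is a half-infinite cylinder bounded by the extra sides.

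A function on the nodes has an \emph{expansion from degree} $s$ if, for every $J$, it is a sum of smooth homogeneous functions on the cover, of degrees $s,\ldots,s-J+1$, plus $O(|z|^{s-J})$. We will use the following summation rule. If the increments of a locally defined function in both lattice directions have expansions from degree $s<-1$, then the function is single valued, and up to a constant it has an expansion from degree $s+1$.

Indeed, the sum of the increments around a large loop tends to zero. Summing around large rectangles shows that the leading terms form a closed $1$-form. By homogeneity it has a homogeneous primitive. Subtract the primitive and repeat.

\begin{lemma}\label{spinor}
Equation (\ref{match}) has a solution on $\M$ that changes sign when the sheets are exchanged, with the following properties.
\begin{enumerate}
\item The extra sides go to the sides of $\Q$. Those of the discs centered over $1$ are vertical, and the other two are horizontal.
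\item $\zeta$ has an expansion from degree $-\frac12$. With $X(z)=(\pi z)^{-1/2}$,
\begin{equation}\label{asym}
\zeta=X+b\overline{X'}+O(|z|^{-5/2}).
\end{equation}
\end{enumerate}
\end{lemma}

\pf We integrate discrete exponentials, as in \cite{Ke}. Put $\gamma=2b\in(1,\sqrt2)$, $\phi_0=\arccos(1/\gamma)<\pi/4$, and
$$\alpha=\frac{\gamma\cos\phi-1}{\gamma\cos\phi+1},\qquad\beta=\frac{\gamma\sin\phi-1}{\gamma\sin\phi+1}.$$
Substituting $A\alpha^l\beta^m$ for $\zeta_{l,m}$ and $B\alpha^l\beta^m$ for $\bar\zeta_{l,m}$ turns (\ref{match}) into
$$\Big(\frac{\beta+1}{\beta-1}+i\,\frac{\alpha+1}{\alpha-1}\Big)A=i\gamma B.$$
This holds for $A=e^{i\phi/2}$ and $B=-e^{-i\phi/2}$. For $\theta\in\frac\pi4+\frac\pi2\Z$, define on the closed quadrant $|\arg z-\theta|\le\frac\pi4$
$$\zeta_{l,m}=\frac{\gamma^{3/2}}{\sqrt2\,\pi}\int_{\theta-i\infty}^{\theta+i\infty}\frac{e^{i\phi/2}\sin\phi}{\gamma^2\cos^2\phi-1}\,\alpha^l\beta^m\,d\phi.$$
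Conjugation replaces $e^{i\phi/2}$ by $-e^{-i\phi/2}$ in this integral. So (\ref{match}) holds in each quadrant. Increasing $\theta$ by $2\pi$ changes the sign.

We compare adjacent quadrants by moving the contour. On a vertical half-axis, including $0$, no pole is crossed. On a horizontal half-axis the only possible poles are $\pm\phi_0$, or $\pi\pm\phi_0$, modulo $2\pi$. They are cancelled by zeros of $\alpha^l$ unless $l=0$. So the definitions agree except at $0$.

At $0$ the residues at $\pm\phi_0$ are $-e^{\pm i\phi_0/2}/(2\gamma)$. As $\theta$ passes from $-\frac\pi4$ to $\frac\pi4$, the value $\zeta_{0,0}$ therefore jumps by
$$-i\sqrt{2\gamma}\cos(\phi_0/2)=-i\sqrt{1+\gamma}.$$
From $\frac{3\pi}4$ to $\frac{5\pi}4$ it jumps by $-\sqrt{1+\gamma}$. The two jumps together change its sign. Since $1+\gamma=3-2a$, part 1 follows.

For part 2, put $t=e^{-i\phi}$. On compact parts of the contour, $\alpha^l\beta^m$ is exponentially small in $|z|$. Near $t=0$ we have $\re(zt)\ge|zt|/\sqrt2$, and the integrand, including the prefactor, is
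$$\tfrac1\pi\sqrt{2/\gamma}\;t^{-1/2}(1+O(t^2))\exp\big(-2zt/\gamma+l\,O(t^3)+m\,O(t^3)\big)\,dt.$$
The error terms are convergent power series. At the other end the same holds in the variable $s=1/t$, integrated outward from $0$, with $\bar z$ for $z$ and $-s^{1/2}$ for $t^{-1/2}$. Termwise integration, as in Watson's lemma, gives the expansion uniformly in each quadrant, with the same terms on the whole cover. The two ends contribute $(\pi z)^{-1/2}$ and $-\frac{\gamma}{4\sqrt\pi}\bar z^{-3/2}=b\overline{X'}$, up to $O(|z|^{-5/2})$. \qed

We now assemble the pieces. A second, shifted solution will be needed for odd $h$ in the next subsection. Write $r=|\zeta|$.

\begin{proposition}\label{build}
For $\varepsilon\in\{0,1\}$ there is a solution $U^\varepsilon$ of $\Delta U=g(z(\nabla^2U))$ on a punctured disc about $0$, with
\begin{equation}\label{expand}
U^\varepsilon=\Phi+\tfrac a4r^2+\tfrac\varepsilon4\re\zeta^2+c_\varepsilon+B_\varepsilon+O(r^6).
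\end{equation}
Here $c_\varepsilon$ is a constant, and $B_\varepsilon$ is homogeneous of degree $4$ and smooth off $0$. Moreover $U^0$ is a solution on all of $\C\setminus\{0\}$, vanishes outside $\Q$, and is piecewise quadratic in the sense of Theorem \ref{square}.
\end{proposition}

\pf For $\varepsilon=0$ use the solution of Lemma \ref{spinor} on $\M$. For $\varepsilon=1$ use $\frac12(\zeta_{l,m}+\zeta_{l-1,m})$, on the part of $\M$ beyond a distant closed curve of arcs that is the same on both sheets. In both cases (\ref{match}) holds, and so does (\ref{asym}) with $X=(\pi(z-\varepsilon))^{-1/2}$. Thus $|z|$ is of order $r^{-2}$, and values at neighboring nodes differ by $O(r^3)$. Let $W$ be the sum of the first three terms in (\ref{expand}), and put
$$f_0=4\partial_\zeta W=-\frac1{\pi\zeta}+a\bar\zeta+\varepsilon\zeta.$$

{\it Step 1: the values of $f$.} Lemma \ref{refine} defines $\zeta$ at all corners of all stages. Along a side belonging to $D$, prescribe $df=z_Dd\zeta+r_Dd\bar\zeta$. This sums to zero around every disc, and by Lemma \ref{refine} around every gap. It is odd under the exchange of sheets, so it also sums to zero around the cylinder. Hence it defines an odd function $f$. For $\varepsilon=0$ we have $df=0$ on the extra sides, so $f=0$ there.

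Consider neighboring nodes with midpoint $z_*$ and values $\zeta$ and $\zeta'=\zeta+\delta$. The increment of $f$ is $z_*\delta+(a\pm b)\bar\delta$, with the upper sign for horizontal neighbors and the lower sign for vertical ones. The increment of $f_0$ is $(\frac1{\pi\zeta\zeta'}+\varepsilon)\delta+a\bar\delta$. By (\ref{asym}), with $X'$ evaluated at $z_*$,
$$\frac1{\pi\zeta\zeta'}+\varepsilon=z_*+b\,\frac{\overline{X'}}{X'}+O(|z|^{-1}),\qquad\frac{\overline{X'}}{X'}\,\delta=\pm\bar\delta+O(|z|^{-5/2}).$$
So the two increments differ by $O(|z|^{-5/2})$. By the summation rule and oddness, $f-f_0(\zeta)$ has an expansion from degree $-\frac32$.

In the gaps and discs of stage $0$ next to a node $z$, every corner is reached from the node by a path of sides of $\zeta$-length $O(r^3)$. This follows from part 3 of Lemma \ref{refine}. Along such a path both $df$ and $df_0$ equal $z\,d\zeta+O(|d\zeta|)$. Therefore
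\begin{equation}\label{grad}
f-f_0(\zeta)=O(r^3)\quad\text{on all sides, as }r\to0.
\end{equation}

{\it Step 2: the values of $U$.} Along the sides, prescribe $dU=\frac12\re(f\,d\zeta)$. This form is exact on each translate of a plane $L_D$. Its integral around a gap therefore equals the sum of its integrals around the subgaps after $j$ splittings. That sum is $O(\sum\sigma_{G'}^2)$, so it is zero.

By (\ref{grad}), the increments of $U-W(\zeta)$ between nodes are $O(|z|^{-3})$, and they have expansions. By the summation rule, $U$ is single valued and satisfies (\ref{expand}) at the nodes. Here $B_\varepsilon$ is the term of degree $-2$ in $z$, written as a function of $(\pi z)^{-1/2}$. By (\ref{grad}), the expansion then holds at all corners. For $\varepsilon=0$ we normalize $U=0$ on the extra sides.

For each disc $D$ on the cover we now have a quadratic $Q_D$, with $z(\nabla^2Q_D)=z_D$ and $\Delta Q_D=r_D$, such that $Q_D=U$ and $4\partial_\zeta Q_D=f$ on all sides of $D$.

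{\it Step 3: the pieces.} Follow $\partial D$ counterclockwise. The values of $\zeta$ at its corners of stage $j$ form a closed plane polygon. Let $\omega_D^j$ be its winding number, taken to be zero before $D$ appears. Passing to stage $j+1$ adds winding numbers of triangles of total area $O(\sum\sigma_G^2)$, summed over the gaps of that stage. Only finitely many gaps of stage $0$ affect a compact subset of $\C\setminus\{0\}$. On such a subset we thus have $\sum_D\|\omega_D^j-\omega_D\|_{L^1}\to0$ for some integer valued functions $\omega_D$.

We claim that $\omega_D\ge0$. Split the sides as in part 2 of Lemma \ref{refine}, ordering the summands along their arcs. This changes $\omega_D^j$ by $o(1)$ in $L^1$. The slopes, including that of an extra side, are now $z_D+r_De^{i\theta}$ with $\theta$ increasing through one full turn. The corresponding plane edges are parallel to $e^{-i\theta/2}$.

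For a point $o$ on none of the edge lines, follow the quantity $(\zeta-o)e^{i\theta/2}$. Move $\zeta$ along each edge with $\theta$ fixed, and increase $\theta$ at each vertex. Along an edge the imaginary part is a nonzero constant. So the real axis is crossed only counterclockwise. The total change of argument is $(2\omega+1)\pi$, where $\omega$ is the winding number about $o$. Hence $2\omega+1\ge0$, which proves the claim.

The winding numbers of all discs and gaps of one stage add up to that of the boundary of the cylinder. Those of the gaps tend to zero in $L^1_{\rm loc}$. For $\varepsilon=0$ this gives $\sum\omega_D=\mathbf 1_\Q$. For $\varepsilon=1$ it gives $\sum\omega_D=1$ on a punctured disc, by (\ref{asym}). So the sets $\{\omega_D=1\}$ partition these regions, up to null sets. Define
$$U^\varepsilon=\sum_D\omega_DQ_D.$$

{\it Step 4: the equation.} Let $\chi$ be a test function supported off $0$, and in the punctured disc if $\varepsilon=1$. Let $\Psi_D$ be $Q_D$ or a fixed first derivative of $Q_D$. Sum the integrals $\oint\chi\Psi_D\,dx_i$ over the disc polygons of stage $j$. The extra sides contribute nothing.

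Regroup the other sides by gaps. Around a gap $G$ the integrand is continuous, with oscillation $O(\sigma_G)$, so it contributes $O(\sigma_G^2)$. Letting $j\to\infty$ in Green's formula gives
$$\sum_D\int\omega_D\nabla(\chi\Psi_D)=0.$$
Hence $\nabla^2U^\varepsilon=\sum\omega_D\nabla^2Q_D$ as distributions. So $U^\varepsilon$ is locally $C^{1,1}$. It is a solution, because $g(z_D)=r_D$ and $g(0)=0$.

The piece of $D$ lies within $O(r^3)$ of one of its corners. There $Q_D-W-c_\varepsilon-B_\varepsilon$ has value $O(r^6)$ and gradient $O(r^3)$, and its Hessian is bounded nearby. This gives (\ref{expand}).

Finally, all changes after stage $j$ take place within distance $C\sigma_G$ of the polygons of the gaps $G$ of stage $j$. Outside these closed neighborhoods and $\partial\Q$, all $\omega_D$ are locally constant. The total area of the neighborhoods tends to zero locally. So $U^0$ is quadratic near almost every point. \qed

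\noindent{\it Proof of Theorem \ref{square}.} Here $k=0$, so both $U^0$ and the zero function are solutions. Since $U^0\to\infty$ at the origin, (\ref{max}) gives $U^0\ge0$. Part 2 of Proposition \ref{limit} now gives $u=U^0$. As $\Delta U^0>0$ almost everywhere in $\Q$, we have $\bar\Omega=\Q$. Theorem \ref{exist} gives $S=\Q$. \qed

\subsection{The sandpile model in $\Z^2$, with $h\to-\infty$}

Let $R^-$ and $R^+$ be the smallest and largest distances from the origin to $\partial S$.

\begin{theorem}\label{rate}
There are absolute constants $c,C>0$ such that for all $h\le1$, with $k=2-h$ and $R=(\pi(k+a))^{-1/2}$,
$$\Big|\frac{R^\pm}R-1\Big|\le\frac C{k^2},\qquad\frac{R^+}{R^-}\ge1+\frac c{k^2}.$$
The boundary segments facing the axes have lengths between $cR/k$ and $CR/k$.
\end{theorem}

For the upper bounds, we use the solutions $U^\varepsilon$ near their singularity as barriers. For the lower bounds we follow the plan of Kalinin \cite{Ka}: a bound on the axis, a smallness estimate, and a barrier on a triangle. We need a different smallness estimate, uniform in $k$.

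\medskip\noindent{\it Proof of the upper bounds.} We may assume that $k$ is large. For $\kappa>0$ put
$$R_\kappa=(\pi\kappa)^{-1/2},\qquad\phi_\kappa=\tfrac\kappa4(r^2-R_\kappa^2)-\tfrac1{2\pi}\log(r/R_\kappa).$$
Then $\Delta\phi_\kappa=\kappa$ off $0$, and $\phi_\kappa\ge0$ with equality at $r=R_\kappa$. Proposition \ref{limit} gives $u\le\phi_k$. Since $u$ is nonincreasing along rays, it vanishes for $r\ge R_k$.

Take $\varepsilon\equiv k\pmod2$. By (\ref{pde}) and periodicity, $V=U^\varepsilon-\frac\varepsilon4\re\zeta^2+\frac k4r^2$ is a solution for background $h$. For $r\le2R$ we have $\nabla^2B_\varepsilon=O(1/k)$ and $r^6=O(k^{-3})$. So, for a large constant $C_0$, the functions
$$V-B_\varepsilon\pm\frac{C_0}{4k}r^2$$
are a subsolution and a supersolution there. Up to additive constants they equal $\phi_{\kappa_\pm}+O(k^{-3})$, where $\kappa_\pm=k+a\pm C_0/k$. Proposition \ref{limit} gives
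$$u\ge\phi_{\kappa_+}-Ck^{-3}\quad(r\le R_{\kappa_+}),\qquad u\le\phi_{\kappa_-}+Ck^{-3}\quad(r\le2R).$$
By monotonicity, also $u\le Ck^{-3}$ for $r\ge R_{\kappa_-}$.

From now on replace $u$ by $\lambda^{-2}u(\lambda\,\cdot)$, with $\lambda=R/k$. Then $\lambda^2$ has order $k^{-3}$, the radius $R$ becomes $k$, and the radii $R_{\kappa_\pm}$ become $k+O(1/k)$. For a unit vector $\nu$, put $t=k-x\cdot\nu$ and let $y$ be the perpendicular coordinate. Taylor expansion of $\phi_{\kappa_\pm}$ gives an absolute constant $M$ with
\begin{equation}\label{flat}
\big|u-\tfrac k2t_+^2\big|\le M\qquad(|t|,|y|\le2).
\end{equation}

Put $\tau=(4M+1)/k$. For large $k$,
$$(k+1+2M)(1-\tau)^2\le k-2M,\qquad(k-2M)(1+\tau)^2\ge k+2M.$$
By (\ref{flat}), the subsolution $\frac12(k+1+2M)(t-\tau)^2-My^2$ is at most $u$ on the boundary of $[\tau,1]\times[-1,1]$. Likewise, the nonnegative supersolution $\frac12(k-2M)(t+\tau)^2+My^2$ is at least $u$ on the boundary of $[-1,1]^2$. Both inequalities extend inside. On the line $y=0$ we conclude that $u>0$ for $\tau<t\le1$, and $u=0$ at $t=-\tau$.

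Hence the rescaled boundary lies in the annulus $|r-k|\le\tau$. This is the first assertion. A segment in this annulus has bounded length, which gives the upper bound for the segments.

\medskip\noindent{\it Proof of the lower bounds.} Now let $t$ be the distance to the right supporting line and $y=x_2$. Put $w=\frac K2t^2-u$ and $\rho=\sqrt{t^2+y^2}$. By (\ref{flat}), $w\le C$ on the half-disc $t\ge0$, $\rho\le1$. For the finitely many remaining $k$, the same holds after scaling so that the line is at distance $2$ from the source.

The function $w$ is subharmonic on the half-disc, even in $y$, nondecreasing in $|y|$, and zero at $t=0$. We claim that $w(t,0)\le0$. Otherwise $u(t_1,\cdot)\le\frac K2(t_1-t_0)^2$ for some $0<t_0<t_1$. The function $\frac K2(t-t_0)_+^2$ is a nonnegative supersolution, since $g(1)=1$. So $u$ would vanish for $t\le t_0$, contrary to the choice of the line. Comparison with harmonic measure in a quarter disc now gives $w\le C\rho^2$.

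By convexity and symmetry, $\Omega$ contains the region $|y|<t\le1$, so $|\Delta w|\le1$ there. For $t\le\frac12$ and $0<\eta\le\frac18$ we claim that
$$w(t,\eta t)\le C\eta^{3/2}t^2.$$
We may assume that the left side is positive. Harnack's inequality for $Ct^2-w$, with $t$ fixed, then gives $|w|\le Ct^2$ on the disc of radius $t/4$ about $(t,0)$. The claim follows from the interior $C^{1,1/2}$ estimate, since $w(t,0)\le0$ and $w_y(t,0)=0$.

Thus $w-C\eta^{1/2}ty$ is nonpositive on both sides of the sector $y>\eta t>0$, for $\rho\le\frac12$. The opening of this sector is less than $\pi/2$. Harmonic measure in the sector, together with monotonicity for $y\le\eta t$, gives
$$w\le C(\eta^{1/2}+\rho^{\beta})\rho^2\qquad(t,y\ge0,\ \rho\le\tfrac12),$$
with $\beta=\beta(\eta)>0$. Choose $\eta$ and then $\rho_0$ small, independently of $k$. We obtain $w\le\rho_0^2/16$ on the segment $t+y=\rho_0$.

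On the triangle $t,y\ge0$, $t+y\le\rho_0$, consider
$$\psi=\tfrac K2t^2-\tfrac14(t+y-\rho_0/2)_+^2.$$
It is a solution, because $g(1)=1$ and $g(1\pm i)=0$. It is at most $u$ on the three sides, hence inside. So $u>0$ where $t>0$ and $t+|y|<\rho_0/2$, and the rescaled boundary contains a segment of length $\rho_0$. Its midpoint is at a distance of order $k$ from the source. The two lower bounds follow, the first by Pythagoras' theorem. \qed

\end{document}
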